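\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ft}{\mathfrak t}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\bl}{\bar\lambda}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\jz}{\langle z\rangle}

\begin{document}

\title[Resonance expansions for Sinai billiard flows]{Resonance Expansions up to Half the Minimal Expansion Rate for Finite Horizon Sinai Billiard Flows}
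\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the correlations of Lipschitz observables for a planar finite horizon Sinai billiard flow are finite sums of resonant terms, up to an error $O(e^{-\upsilon t})$, for every $\upsilon<\chi/2$. Here $\chi$ is the minimal expansion rate of the flow, so this is Tsujii's bound for smooth contact Anosov flows. It replaces the small rate obtained by Baladi, Demers and Liverani, and it shows that their set of resonances is always finite.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

This paper concerns the long-time expansion of correlations for the planar Sinai billiard flow with finite horizon. Sinai \cite{Si} proved that the flow is mixing. Exponential mixing of the collision map is due to Young \cite{Y}, and a spectral proof was given by Demers and Zhang \cite{DZ}. For the flow, the superpolynomial bound of Melbourne \cite{Me} and the stretched exponential bound of Chernov \cite{Ch} were followed by the exponential bound of Baladi, Demers and Liverani \cite{BDL}.

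The main theorem of \cite{BDL} expands correlations as finite sums over resonances, with an error $O(e^{-\upsilon t})$ for $\upsilon$ below a constant $\upsilon_{Do}$. This constant comes from a Dolgopyat argument \cite{Do,Li}, with cancellation exponent $1/1222$, and is very small. It is less than $\frac16\log\Lambda$, where $\Lambda$ is the hyperbolicity constant in \eqref{eq:chi} below. The same paper shows that the resonances are discrete in $\Re z>-\frac14\log\Lambda$, and asks for tables on which there are infinitely many of them. We know of no later improvement of these ranges. See \cite{DL2} for a recent survey, and \cite{Th} for resonances of the collision map.

Much more is known without singularities. Tsujii \cite{Ts1,Ts2} proved that a smooth three-dimensional contact Anosov flow with minimal expansion rate $\chi$ has finitely many resonances in $\Re z\ge-\upsilon$ for each $\upsilon<\chi/2$; see also \cite{FT,NZ,CG}. The bound is attained by geodesic flows of constant curvature \cite{DFG}. These proofs are microlocal, and they do not apply to the discontinuities and unbounded derivatives of a billiard. We show here that the conclusion holds nonetheless.

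As in \cite{DL,DZ,BDL}, we test distributions on stable curves and follow short curves until they become long. From Faure and Guillarmou \cite{FG} and Ceki\'c and Guillarmou \cite{CG} we take the idea that resonant states are almost invariant along the unstable direction, and that this regularity can be played against hyperbolic scaling. The splitting of a vector field in Section~\ref{sec:slide} is the one used in linear response theory \cite{Ru}, and the oscillation comes from the contact form, as in \cite{Li}. The new ingredient is an estimate on \emph{square variations}. Moving a stable curve sideways creates errors that are integrals over disjoint arcs of a fixed family of curves, and the squares of these integrals are summable. This gives half a derivative in $L^2$, which is exactly what Plancherel's theorem needs. No approximate foliations or homogeneity strips are used.

We do not prove that $\chi/2$ is optimal for a given table. As for smooth flows of variable expansion, the true threshold may be larger; see \cite{Moy} for the role of the pressure in that setting.

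\subsection{The main results (Theorem~\ref{main} and Corollary~\ref{cor:finite})}

Consider finitely many convex scatterers in $\mathbb T^2$, with disjoint closures and $C^3$ boundaries of curvature $\cK\ge\cK_{\min}>0$. Assume that the horizon is finite, so that the free flights satisfy $0<\tau_{\min}\le\tau\le\tau_{\max}<\infty$. Let $\Phi_t$ be the billiard flow on $\Omega_0=\{\text{table}\}\times\mathbb S^1$, and let $\nu$ be the normalised Liouville measure. Let $\Lip$ be the space of Lipschitz functions on $\Omega_0$, with norm $|\cdot|_{\Lip}$. Such functions need not be continuous across collisions; the velocity is an example.

For a trajectory segment $\gamma$ without tangencies, let $J(\gamma)$ be the factor by which an infinitesimal beam of parallel rays widens along $\gamma$. The \emph{minimal expansion rate} is
\[
\chi=\liminf_{t\to\infty}\ \frac1t\inf_{|\gamma|=t}\log J(\gamma).
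\]
A flight of duration $s$ after a collision widens the beam by at least $1+2\cK_{\min}s$. By concavity,
\begin{equation}\label{eq:chi}
\chi\ \ge\ \frac{\log(1+2\cK_{\min}\tau_{\max})}{\tau_{\max}}\ \ge\ \frac{\log(1+2\cK_{\min}\tau_{\min})}{\tau_{\max}}=:\log\Lambda .
\end{equation}

\begin{theorem}[Resonance expansion up to $\chi/2$]\label{main}
There are a set $\Res\subset\{-\chi/2<\Re z<0\}$, possibly empty, and for each $z\in\Res$ finitely many bounded bilinear forms $\Pi_{z,k}$ of finite rank on $\Lip\times\Lip$, with the following property. For every $\upsilon<\chi/2$, the set $\Res_\upsilon=\Res\cap\{\Re z\ge-\upsilon\}$ is finite, and there is $C_\upsilon$ such that
\[
\Big|\int f\cdot g\circ\Phi_t\,d\nu-\int f\,d\nu\int g\,d\nu-\sum_{z\in\Res_\upsilon}\sum_k\Pi_{z,k}(f,g)\,t^ke^{zt}\Big|\le C_\upsilon|f|_{\Lip}|g|_{\Lip}\,e^{-\upsilon t}
\]
for all $f,g\in\Lip$ and $t\ge0$.
\end{theorem}

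By \eqref{eq:chi}, this range is more than three times the upper limit $\frac16\log\Lambda$ for $\upsilon_{Do}$. The class of observables is also larger than in \cite[Theorem 1.2]{BDL}, where $f$ is $C^2$ and continuous across collisions. The proof does not use the results of \cite{BDL}.

For $\upsilon_{ess}<\frac14\log\Lambda$, \cite[Theorem 1.4]{BDL} gives a Banach space $\mathcal B$ on which the spectrum of the generator $X$ of the flow in $\Re z>-\upsilon_{ess}$ is an at most countable set $\Sigma$ of isolated eigenvalues.

\begin{cor}[Finiteness of the discrete spectrum]\label{cor:finite}
For every table and every $\upsilon_{ess}$, the set $\Sigma$ is finite and is contained in $\Res\cup\{0\}$.
\end{cor}

Section~\ref{sec:def} introduces the curves and the norms, and Section~\ref{sec:prelim} gives growth and distortion bounds. The square variation estimates are proved in Section~\ref{sec:square}. They yield a meromorphic continuation in Section~\ref{sec:mero} and the high frequency bound in Section~\ref{sec:cancel}. Section~\ref{sec:end} completes the proofs.

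\medskip
{\bf Notation.} We fix $0<\upsilon<\chi/2$ and $\beta\in(\upsilon/\chi,1/2)$, and prove the theorem for all rates smaller than $\upsilon$. The constants $C,c>0$, and those implicit in $\lesssim$ and $\asymp$, depend only on the table, on $\upsilon,\beta$, and on exponents fixed along the way. We write $\jz=1+|z|$ and $\|\psi\|_{BV}=\sup|\psi|+\operatorname{Var}\psi$.

\section{Definition of the curves and of the norms}\label{sec:def}

\subsection{Coordinates and focal distances}

Let $T:M\to M$ be the collision map, in the usual coordinates $(r,\vf)$. Tangencies count as collisions, so $T$ is a bijection. We use the following facts from \cite[Chapters 2--4]{CM}. The singularity set $\bigcup_{j\le n}T^j\partial M$ of $T^{-n}$ consists of $\partial M$ and finitely many smooth increasing curves, which meet at finitely many points. On each complementary domain, $T^{-n}$ is smooth and has continuous boundary values. Forward images of nondecreasing curves are increasing curves of bounded length. The involution $\vf\mapsto-\vf$ conjugates $T$ to $T^{-1}$. We write
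\[
x_j=T^{-j}x,\qquad t_n(x)=\sum_{j=1}^n\tau(x_j).
\]

Fix a lift of each scatterer to $\mathbb R^2$. For $x\in M$, let $\mathsf q$ be the collision point and $e(\theta)=(\cos\theta,\sin\theta)$ the outgoing velocity. Put $\sigma=\mathsf q\cdot e(\theta)$ and $p=\mathsf q\cdot e(\theta+\frac\pi2)$. Then $(\theta,p)$ identifies each component of $M$ with a closed annulus in a copy of the cylinder of oriented lines. Distances refer to these coordinates unless otherwise stated, and functions on $M$ are extended by zero. With $\theta^-=\theta\circ T^{-1}$ the incoming direction,
\begin{equation}\label{eq:forms}
\begin{gathered}
d\theta=\cK\,dr+d\vf,\qquad d\theta^-=\cK\,dr-d\vf,\qquad d\xi:=\cos\vf\,dr=dp+\sigma\,d\theta,\\
\alpha:=\sin\vf\,dr=d\sigma-p\,d\theta,\qquad d\tau=T^*\alpha-\alpha .
\end{gathered}
\end{equation}
The invariant area is $d\mu=d\theta\,dp=\cos\vf\,dr\,d\vf$.

A tangent vector with $d\xi+D\,d\theta=0$ represents a beam that focuses at distance $D$ ahead of the collision. Put
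\[
m=\frac{\cos\vf}{2\cK},\qquad H(m,D)=\frac{mD}{m+D},\qquad m_j=m(x_j).
\]
By \eqref{eq:forms}, the incoming beam focuses at distance $H(m,D)$, and $|d\theta|=\frac m{m+D}|d\theta^-|$. So the image of the vector under $T^{-n}$ has focal distance $D_n$, and its component $|d\theta|$ is divided by $\lambda_n$, where
\begin{equation}\label{eq:rec}
D_0=D,\qquad D_{j+1}=\tau(x_{j+1})+H(m_j,D_j),\qquad \lambda_n=\prod_{j<n}\frac{m_j}{m_j+D_j}.
\end{equation}
For $D\ge\tau_{\min}/2$, each factor is at most $\lambda_*=(1+\cK_{\min}\tau_{\min})^{-1}<1$. Note also that
\begin{equation}\label{eq:H}
H(m,D)-H(m,D')=\frac m{m+D}\,\frac m{m+D'}\,(D-D').
\end{equation}

\subsection{Stable curves and transversals}

Let $D_{\max}=\tau_{\max}+\cK_{\min}^{-1}+1$. A $C^2$ graph $p=P(\theta)$ is \emph{admissible} if $|P''|\le B_0$ and if its focal distance $D=-P'-\sigma$ lies in $[\tau_{\min}/2,D_{\max}]$ at all its points in $M$. Such a graph crosses each boundary circle in one direction only, so its part in $M$ is connected. An admissible graph contained in $M$ is a \emph{stable curve}. It is \emph{strict} if $D\in[\tau_{\min},D_{\max}-1]$. Small translates of a strict curve in the $p$ direction are admissible, since $\sigma$ is uniformly continuous.

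The \emph{length} $|V|$ of a stable curve is that of its $\theta$-interval. Along $V$ we have $d\vf/dr\le-\cK$. Hence $|V|\le\pi$, and $V$ has bounded length in $(r,\vf)$. The curves $\{r=\text{const}\}$, $\{\theta=\text{const}\}$ and the components of $\partial M$ are called \emph{transversals}.

\begin{lemma}[Invariance]\label{lem:inv}
If $B_0$ is large, the preimage under $T$ of a stable curve or of a transversal consists of boundedly many strict stable curves, up to finitely many points.
\end{lemma}

\begin{proof}
The curve is nonincreasing in $(r,\vf)$. So it meets the singularities of $T^{-1}$ in boundedly many points, and $|d\theta^-|\asymp|dr|+|d\vf|$ along it. Its incoming focal distance $D^-$ is $H(m,D)$ for a stable curve, $m$ for $\{\theta=\text{const}\}$, and $0$ otherwise. Thus $0\le D^-\le m$, which gives strictness. The preimage has slope $-\sigma^--D^-$, where $\sigma^-$ is the position of the collision point on the incoming line, a Lipschitz function of $(r,\vf)$. Differentiating in $\theta^-$ bounds the new second derivative by $C+\lambda_*^3B_0$.
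\end{proof}

Let $\cG_n(V)$ be the set of components of $T^{-n}V$. For $V'\in\cG_n(V)$, let $\bl(V')$ be the supremum of $\lambda_n$ on $T^nV'$, computed from the tangent vectors of $V$.

\subsection{The transfer operator and the norms}

For $z\in\mathbb C$, put $\cL_zF=(e^{-z\tau}F)\circ T^{-1}$. By \eqref{eq:forms}, $\cL_z$ commutes with $\nabla=d+z\alpha$ away from singularities.

On a stable curve $V$ with left endpoint $\theta_0$, the form $\alpha$ has the bounded primitive $a_V=\sigma-\int_{\theta_0}^\theta P$. Changing variables gives
\begin{equation}\label{eq:pull}
\int_V(\cL_z^nF)\,e^{za_V}\psi\,d\theta=\sum_{V'\in\cG_n(V)}e^{-zt(V')}\int_{V'}F\,e^{za_{V'}}\,(\lambda_n\psi)\circ T^n\,d\theta ,
\end{equation}
where $t(V')$ is a constant within $O(1)$ of the values of $t_n$ on $T^nV'$. Define
\[
[F]_V=\sup\Big\{\Big|\int_VFe^{za_V}\psi\,d\theta\Big|:\ \|\psi\|_{BV}\le1\Big\}.
\]
A function of bounded variation is a superposition of indicators of intervals. So, up to a constant, it suffices to take for $\psi$ the indicator of a subarc.

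Let $\fF$ be the Banach space of bounded Borel functions on the set of stable curves (with its $C^1$ topology), with the supremum norm $\|\cdot\|$. A bounded Borel function $F$ on $M$ defines the element $V\mapsto\int_VF\,d\theta$ of $\fF$. Let $\fB\subset\fF$ be the closure of these elements. For $F\in\fF$ and a curve $V$ over $(\theta_0,\theta_1)$, we set
\[
\int_VF\psi\,d\theta:=\psi(\theta_1)F(V)-\int F\big(V|_{(\theta_0,\theta)}\big)\,d\psi(\theta).
\]
This is bounded by $\|F\|\,\|\psi\|_{BV}$. On $\fB$, additivity, changes of variables and Fubini's theorem hold by density.

The change of variables makes $\cL_z$ an entire family of operators on $\fF$. It preserves $\fB$, and it evaluates its argument on strict curves only. For $\Re z\ge0$ we have $\|\cL_z\|\lesssim\jz e^{-\tau_{\min}\Re z}$. Fix $z_0>1$ with $\|\cL_{z_0}\|\le\frac12$. From now on $z$ lies in the strip
\[
\cS=\{-\upsilon<\Re z<z_0+1\}.
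\]

Fix also a finite smooth partition of unity $(\pi_i)$ near $M$. We take each $\pi_i$ supported in a parallelogram foliated by parallel admissible segments $V_{i,y}$ with $D\ge D_{\max}-\frac12$. Then
\begin{equation}\label{eq:charts}
\int_MF\Psi\,d\mu=\sum_i\int dy\int_{V_{i,y}}F\,\Psi\pi_i\,d\theta .
\end{equation}
The right side makes sense for $F\in\fF$, and is $O(\|F\|\,|\Psi|_{C^1})$.

Finally, for $|f|_{\Lip}\le1$ put
\[
f_z(x)=\int_0^{\tau(x_1)}e^{-zs}f(\Phi_{-s}x)\,ds,\qquad F_z=\sum_{n\ge0}\cL_z^nf_z\quad(\Re z>0),
\]
so that
\begin{equation}\label{eq:main}
F_z=f_z+\cL_zF_z .
\end{equation}
Integration by parts and differentiation give, for $z\in\cS$,
\begin{equation}\label{eq:source}
|f_z|\lesssim\jz^{-1},\qquad|\nabla f_z|\lesssim|dr|+|d\vf|+|d(r\circ T^{-1})|\quad\text{a.e.}
\end{equation}
A \emph{source term} is a bounded linear functional of $f$ that is analytic in $z\in\cS$.

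\section{Preliminary lemmas}\label{sec:prelim}

\subsection{Growth and distortion}

\begin{lemma}[Distortion]\label{lem:dist}
Let $\gamma$ be an arc on which $T^{-n}$ is continuous, such that each $T^{-j}\gamma$, $0\le j\le n$, is a monotone curve of bounded length in $(r,\vf)$. Let $D:\gamma\to[\tau_{\min}/2,D_{\max}]$ have variation $O(1)$, and put $\bl=\sup_\gamma\lambda_n$. Then $\operatorname{Var}D_j\lesssim1$ for $j\le n$, and
\[
\|\lambda_n\|_{BV}\lesssim\bl\log^2(e/\bl),\qquad e^{\upsilon\sup_\gamma t_n}\|\lambda_n\|_{BV}\lesssim\bl^{1-\beta}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rec} and \eqref{eq:H}, $\operatorname{Var}D_{j+1}\le C+\lambda_*^2\operatorname{Var}D_j$. Next,
\[
|d\lambda_n|\lesssim\lambda_n\sum_{j<n}\big(|d\log\cos\vf_j|+|dr_j|+|d\vf_j|+|dD_j|\big).
\]
Since $\vf_j$ is monotone and $\lambda_n\lesssim\min(\bl,\cos\vf_j)$,
\[
\int_\gamma\lambda_n\,|d\log\cos\vf_j|\lesssim\int_0^1\min(\bl,s)\frac{ds}s=\bl\log(e/\bl).
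\]
As $n\lesssim\log(e/\bl)$, the first bound follows.

In reversed time, the beam leaving $x_0$ is divergent, and it widens by a factor $\asymp\lambda_n^{-1}$ on its way to $x_n$. A divergent beam widens at least as much as a parallel one. Hence $e^{\upsilon t_n}\lesssim\lambda_n^{-\beta'}$ for a fixed $\beta'\in(\upsilon/\chi,\beta)$. By \eqref{eq:forms}, $t_n$ varies by $O(1)$ on $\gamma$. This gives the second bound.
\end{proof}

We use Bunimovich's complexity bound \cite[\S8]{BSC}, \cite[Lemma 5.2]{BD}: at most $Cn$ singularity curves of $T^{\pm n}$ pass through or end at any point.\footnote{Its proof adds a bounded number of curves for each tangency along the trajectory of the point. So it also applies when some trajectories have only tangential collisions.} By compactness, there is $\delta_n>0$ such that:
\begin{itemize}
\item[(C1)] $\#\cG_n(V)\le Cn$ for every stable curve with $|V|\le\delta_n$;
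\item[(C2)] a ball of radius $\delta_n$ meets at most $Cn$ domains of continuity of $T^n$.
\end{itemize}

\begin{lemma}[Growth]\label{lem:growth}
For each $q>1$ we have $\sum_{V'\in\cG_n(V)}\bl(V')^q\lesssim e^{-cn}$, uniformly in the stable curve $V$.
\end{lemma}

\begin{proof}
Fix a large $n_0$, and let $|V|\le\delta=\delta_{n_0}$. Cut the long elements of $\cG_{n_0}(V)$ into pieces with length in $[\delta/2,\delta]$. The infima of $\lambda_{n_0}$ over these pieces add up to at most $2|V|/\delta\le2$. By (C1) and Lemma~\ref{lem:dist}, the suprema over all pieces, short elements included, add up to at most $2+Cn_0^3\lambda_*^{n_0}\le3$. Iterating gives $\sum\bl(V')\le C_{n_0}3^{n/n_0}$ for any $V$. Since $\bl(V')\le\lambda_*^n$, it suffices to choose $3^{1/n_0}\lambda_*^{q-1}<1$.
\end{proof}

\subsection{The unstable direction}

Define
\[
U_0=\tau_{\min},\qquad u_N=H(m,U_N),\qquad U_{N+1}=(\tau+u_N)\circ T^{-1}.
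\]
By \eqref{eq:H}, $U_N$ and $u_N$ converge uniformly, to functions $U$ and $u$. Fix $N$, and for $j\le N$ write $\hat U_j=U_{N-j}(x_j)$ and $\hat u_j=u_{N-j}(x_j)$.

A vector with $d\xi=u_N\,d\theta$ is mapped by $T^{-j}$ to one with $d\xi=\hat u_j\,d\theta$. Its component $|d\theta|$ is multiplied by $\lambda_j^u=\prod_{k<j}m_k/(m_k+\hat U_k)$. For any $D\in[\tau_{\min}/2,D_{\max}]$, invariance of the area gives
\begin{equation}\label{eq:wronsk}
v_0\lambda_j^u=v_j\lambda_j,\qquad\text{where }v_j=(\hat u_j+D_j)^{-1}\asymp1 .
\end{equation}
In particular $\lambda_j\asymp\lambda_j^u$, whatever the choice of $D$.

Differentiating the recursion and using $d\tau=T^*\alpha-\alpha$, we get, away from the singularities of $T^{-N}$,
\begin{equation}\label{eq:du}
du_N=\sum_{j=0}^N(\lambda_j^u)^2\,(T^{-j})^*\vartheta_j,\qquad
\vartheta_j=\partial_mH\,dm+\big(1_{j<N}\,\partial_DH-1_{j>0}\big)\alpha ,
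\end{equation}
where the derivatives of $H$ are taken at $(m,U_{N-j})$. Thus $\vartheta_j=(\Theta_1+\cK'(r)\Theta_2)\,dr+\Theta_3\,d\vf$, where the $\Theta_i$ are bounded Lipschitz functions of $(r,\vf,U_{N-j})$.

\begin{lemma}\label{lem:U}
The functions $U_N,u_N,U,u$ have variation $O(1)$ along stable curves and transversals.
\end{lemma}

\begin{proof}
Consider $u_N$ on a stable curve $V$. By \eqref{eq:du} and \eqref{eq:wronsk}, the continuous part of its variation is $\lesssim\sum_j\sum_{V'\in\cG_j(V)}\bl(V')^2$. Each $V'\in\cG_j(V)$ contains $O(1)$ singular points of $T^{-1}$. By \eqref{eq:H} and \eqref{eq:wronsk}, each of them creates a jump $O(\bl(V')^2)$. Lemma~\ref{lem:growth} bounds both sums. The other cases follow from the recursion, from Lemma~\ref{lem:inv}, and by letting $N\to\infty$.
\end{proof}

\section{Square variation estimates}\label{sec:square}

Given $h>0$, cover the cylinders by a grid of squares $Q$ of side $\asymp h$, and put
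\[
w(Q)=\sup\{[F]_V:\ |V|\le h,\ V\cap Q\ne\emptyset\},\qquad\cE=\sum_Qw(Q)^2 .
\]
This sum is finite for every $F\in\fF$.

\subsection{Short arcs}

\begin{proposition}\label{prop:short}
There is $h_0>0$ with the following property. Let $h\le h_0$ and $z\in\cS$, and let $F\in\fB$ solve \eqref{eq:main}. If $V_i$ are subarcs of one stable curve $V$, with disjoint interiors and $|V_i|\le h$, then
\[
\sum_i[F]_{V_i}^2\lesssim\cE+h\jz^{-2}.
\]
\end{proposition}

\begin{proof}
Call $V_i$ the \emph{short piece} of generation $0$. On a short piece $S$ of generation $n$, use \eqref{eq:main} and \eqref{eq:pull}. The components of $T^{-1}S$ of length at most $h$ are short pieces of generation $n+1$. The other components are cut into \emph{stopped curves} $S'$ with length in $[h/2,h]$.

Let $\eta=\frac12-\beta$, and choose $n_0$ with $(Cn_0)^{1/n_0}\lambda_*^\eta<1$. Put $h_0=\delta_{n_0}$. By (C1), $V_i$ has at most $C(Cn_0)^{n/n_0}$ short pieces of generation $n$. Writing $\bl(S)$ for the supremum of $\lambda_n$ on $T^nS$, we get
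\begin{equation}\label{eq:few}
\sum_S\bl(S)^\eta\lesssim1 ,
\end{equation}
the sum being over all short pieces of $V_i$.

By Lemma~\ref{lem:dist}, a test function with $\|\psi\|_{BV}\le1$ on $V_i$ becomes one of norm $\lesssim\bl(S)^{1-\beta}$ on $S$, including the factor $e^{-zt}$. So the part carried by the short pieces of generation $n$ tends to zero, and
\begin{equation}\label{eq:expand}
\int_{V_i}Fe^{za_{V_i}}\psi\,d\theta=\sum_{S'}\int_{S'}Fe^{za_{S'}}\psi_{S'}\,d\theta+\text{source term}.
\end{equation}

If $S'$ comes from $S$, then $\|\psi_{S'}\|_{BV}\lesssim\bl(S)^{1-\beta}\|\lambda\|_{BV(S')}$, where $\lambda$ is the one-step factor. The infima of $\lambda$ over these $S'$ add up to at most $2|S|/h$, and its total variation is $O(1)$. Hence $\sum_{S'}\|\lambda\|_{BV(S')}\lesssim1$. The source term is $\lesssim\jz^{-1}\sum_S\bl(S)^{1-\beta}|S|$. As $2-2\beta-\eta=1+\eta$, the Cauchy--Schwarz inequality and \eqref{eq:few} give
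\begin{equation}\label{eq:CS}
[F]_{V_i}^2\lesssim\sum_S\bl(S)^{1+\eta}\Big(\jz^{-2}|S|^2+\sum_{S'\subset T^{-1}S}[F]_{S'}^2\Big).
\end{equation}

Sum over $i$, and group the short pieces of generation $n$ according to the curve $V'\in\cG_n(V)$ that contains them. For a given $V'$, they have disjoint interiors, so $\sum|S|^2\lesssim h$. Their stopped curves have disjoint interiors and length at least $h/2$, and they lie in $O(1)$ stable curves. So each square meets $O(1)$ of them, and $\sum[F]_{S'}^2\lesssim\cE$. Lemma~\ref{lem:growth} concludes the proof.
\end{proof}

\begin{remark}\label{rem:short}
For any $F\in\fF$, denote the first sum in \eqref{eq:expand} by $\mathcal P_z(F;V_i,\psi)$. It is linear in $F$ and $\psi$, and analytic in $z$. Take $h=h_0$ and $z$ in a bounded set. A component of $T^{-1}S$ has length $O(|S|^{1/2})$. So if all $|V_i|\le\ve$, nothing is stopped before a generation that tends to infinity as $\ve\to0$. The proof above then gives
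\[
\sum_i\sup_{\|\psi\|_{BV}\le1}|\mathcal P_z(F;V_i,\psi)|^2\le\kappa(\ve)^2\|F\|^2,\qquad\text{with }\lim_{\ve\to0}\kappa(\ve)=0 .
\]
\end{remark}

\subsection{Sliding a stable curve}\label{sec:slide}

A \emph{strip} is a set $R=\{(\theta,P(\theta)+y):\theta\in I,\ y_0\le y\le y_1\}$, with $|I|\le\pi$, such that the graphs $V_y$ of $P+y$ are admissible. Its width is $\ve=y_1-y_0$. Given a base point $\theta_0\in I$ and a $C^2$ function $\zeta$ compactly supported in the interior of $I$, put
\begin{equation}\label{eq:G}
A=\sigma-\int_{\theta_0}^\theta(P+y)\,d\theta',\qquad G(y)=\int_{V_y}Fe^{zA}\zeta\,d\theta .
\end{equation}
On $R\cap M$, let $D=-P'-\sigma$ and $v=(u+D)^{-1}$. By Lemma~\ref{lem:U}, $v$ has variation $O(1)$ on each $V_y$.

Let $\Gamma$ range over the components of the preimages of transversals. We give this family the finite measure $\varpi$ equal to $dr$ for the transversals $\{r=\text{const}\}$, to $d\theta$ for $\{\theta=\text{const}\}$, and to counting measure for $\partial M$. It does not depend on $R$.

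\begin{proposition}\label{prop:slide}
Let $h\le h_0$, let $R$ have width $\ve\le7h$, and let $F=F_z$ with $\Re z>0$. Then
\begin{equation}\label{eq:slide}
\begin{split}
G(y_1)-G(y_0)={}&\int_{y_0}^{y_1}\!\!\int_{V_y}Fe^{zA}\big(v\zeta'-z(\theta-\theta_0)\zeta\big)\,d\theta\,dy\\
&+\sum_{j\ge0}\int\sum_{\gamma\in\mathcal A_j(\Gamma)}\int_\gamma Fe^{za_\gamma}\psi_\gamma\,d\theta\;d\varpi(\Gamma)+\mathsf s .
\end{split}
\end{equation}
Here $\mathcal A_j(\Gamma)$ is a finite family of arcs of $\Gamma\cap T^{-j-1}R$, independent of $z$. The arcs have disjoint interiors and length at most $\min(h,C\sqrt\ve)$. The $\psi_\gamma$ are linear in $\zeta$ and analytic in $z$, and $\mathsf s$ is a source term. For all $z\in\cS$,
\[
\sum_{\gamma\in\mathcal A_j(\Gamma)}\|\psi_\gamma\|_{BV}^2\lesssim e^{-cj}(1+|z||I|\ve)^2\|\zeta\|_{BV}^2,\qquad|\mathsf s|\lesssim\ve\,(|I|+\jz^{-1})\sup|\zeta| .
\]
\end{proposition}

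\begin{proof}
\emph{Step 1: The divergence theorem.} Use the coordinates $(\theta,y)$ on $R$. Then
\[
dy=d\xi+D\,d\theta,\qquad\alpha=dA+(\theta-\theta_0)\,dy .
\]
Let $F^N=\sum_{n<N}\cL_z^nf_z$ and $Z=\partial_y+v_0\partial_\theta$, with $v_0=(u_N+D)^{-1}$. The field $Z$ satisfies $d\xi=u_N\,d\theta$. By \eqref{eq:wronsk} and invariance of the area,
\begin{equation}\label{eq:Zj}
|d\theta(T^{-j}_*Z)|=v_j\lambda_j,\qquad dy=\pm\lambda_j^{-1}(T^{-j})^*(d\xi+D_j\,d\theta).
\end{equation}
On each domain of continuity of $T^{-N}$ in $R\cap M$,
\begin{equation}\label{eq:div}
\operatorname{div}(F^Ne^{zA}\zeta Z)=e^{zA}\Big(\zeta\,\nabla_ZF^N+F^N\big(v_0\zeta'-z(\theta-\theta_0)\zeta\big)+F^N\zeta\,\partial_\theta v_0\Big).
\end{equation}

The vector field has continuous boundary values, and its first derivatives are integrable. Indeed, the $r_j$ and $\vf_j$ are piecewise monotone along each $V_y$ and have bounded derivatives along $Z$. So the divergence theorem applies. The increment of $G$, computed for $F^N$, is the integral of \eqref{eq:div} minus the flux through the singularity curves.

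By \eqref{eq:source} and \eqref{eq:Zj}, $|\nabla_ZF^N|\lesssim\sum_ne^{\upsilon t_n}\lambda_n\lesssim1$. So the first term of \eqref{eq:div} is a source term of size $O(\ve|I|\sup|\zeta|)$. The second term gives the first integral in \eqref{eq:slide}.

\smallskip
\emph{Step 2: The third term.} We have
\[
\partial_\theta v_0\,d\theta\wedge dy=v_0^2P''\,d\theta\wedge dy-v_0^2\,(du_N-d\sigma)\wedge dy .
\]
Integrate the first part along the transversals $\{\theta=\text{const}\}$. On these, $P''$ is constant and $|dy|=m\,|d\theta^-|$.

For the second part, use \eqref{eq:du}, absorbing $-d\sigma$ into $\vartheta_0$. By \eqref{eq:wronsk} and \eqref{eq:Zj}, the $j$th summand is the pullback by $T^{-j}$ of
\[
\pm\lambda_jv_j^2\,\vartheta_j\wedge(d\xi+D_j\,d\theta)=\lambda_j\big(\Theta+\cK'(r)\Theta'\big)\,dr\wedge d\vf .
\]
Here $\Theta,\Theta'$ are bounded Lipschitz functions of $(r,\vf,\hat U_j,D_j)$. Integrate this over $T^{-j}R$ along the transversals $\{r=\text{const}\}$, on which $\cK'$ is constant.

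\smallskip
\emph{Step 3: The flux.} Apart from finitely many points, a point of a singularity curve has exactly one tangency $x_j\in\partial M$, with $0\le j\le N$. For $j\ge1$ the curve has two sides, according to whether nearby trajectories hit or miss that scatterer. For $j=0$ there is only the first side.

On the side where they hit it, the flux form at $x_j$ is $\pm v_j\lambda_j(d\xi-\hat u_j\,d\theta)$. It vanishes on $\partial M$, where $d\xi=0$ and $\hat u_j=0$.

On the other side, the limiting beam passes through $x_j$ without reflection. So $\hat u_j$ is replaced by $\hat U=U_{N-j+1}(x_j)$, and the flux form is
\[
\pm\lambda_j\,\frac{\hat U}{\hat U+D_j}\,d\theta\quad\text{on }\partial M .
\]
The boundary value of $F^N$ from this side is $e^{-zt_j}(\cL_zF^{N-j})(x_j)$ plus a source term.

\smallskip
\emph{Step 4: Bounds on the arcs.} Consider a transversal $\{r=\text{const}\}$ or a component of $\partial M$. Its image under $T^j$ consists of nondecreasing curves, along which $\theta$ and $y$ are monotone. So each interval of continuity of $T^j$ contains $O(1)$ arcs $\gamma$ that are mapped into $R$. Let $\bl$ be the supremum of $\lambda_j$ on $T^j\gamma$. Since $d\xi=0$ on the transversal, \eqref{eq:Zj} shows that $\gamma$ has length $O(\bl\ve)$ in $(r,\vf)$. It also shows that $\lambda_j\asymp|d\theta/d(\theta\circ T^j)|$ along $\gamma$. Time reversal turns this ratio into the function $\lambda_j$ of the stable curves in the preimage of a transversal. So Lemma~\ref{lem:growth} gives
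\begin{equation}\label{eq:arcs}
\sum_\gamma\bl^{\,2-2\beta}\lesssim e^{-cj}.
\end{equation}

On $T^j\gamma$, the value of $F^N$ (for the flux, its boundary value) is $e^{-zt_{j+1}}$ times a partial sum of the series for $F_z$ at $x_{j+1}$, plus a source term $O(\jz^{-1}\bl^{-\beta})$. The source terms contribute $\lesssim\jz^{-1}\ve\sum_j\sum_\gamma\bl^{\,2-\beta}\sup|\zeta|$, which is within the stated bound.

We regard the rest as an integral over the stable arcs $T^{-1}\gamma$, each cut into $O(1)$ arcs of length at most $h$. Along such an arc $\gamma'$, the function $(A-t_{j+1})\circ T^{j+1}$ is the sum of three terms:
\begin{itemize}
\item the primitive $a_{\gamma'}$;
\item a constant equal to $-t_j+O(1)$;
\item a primitive of $-(T^{j+1})^*\big((\theta-\theta_0)\,dy\big)$, whose variation is at most $|I|\ve$.
\end{itemize}
Lemma~\ref{lem:dist} applies to $T^j\gamma$. Together with Lemma~\ref{lem:U}, it bounds the norm of the test function by $C\bl^{1-\beta}(1+|z||I|\ve)\|\zeta\|_{BV}$. Now use \eqref{eq:arcs}.

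A transversal $\{\theta=\text{const}\}$ occurs only for $j=0$. It meets $R$ in one arc, on which $\int m\,|d\theta^-|\le\ve$ and whose $\theta^-$-length is $O(\sqrt\ve)$. Its preimage consists of $O(1)$ stable arcs, and we cut the long ones into pieces with length in $[h/2,h]$. The norms $\|m\|_{BV}$ of all the pieces add up to $O(\ve/h+1)=O(1)$. The other factors are bounded as above, and the source term is $O(\ve|I|\sup|\zeta|)$.

\smallskip
\emph{Step 5: The limit $N\to\infty$.} We have $F^N\to F_z$ and $U_N\to U$ uniformly, and all the bounds above are uniform in $N$. For $\Re z>0$, the $j$th terms are $O(e^{-cj}\sup|F^N|)$. Dominated convergence gives \eqref{eq:slide}. The source terms converge locally uniformly on all of $\cS$.
\end{proof}

\section{Meromorphic continuation of the resolvent}\label{sec:mero}

\begin{proposition}\label{prop:mero}
The operators $f\mapsto F_z$, from $\Lip$ to $\fB$, extend meromorphically to $\cS$, and their singular Laurent coefficients have finite rank. Away from the poles, the extension satisfies \eqref{eq:main} and \eqref{eq:slide}.
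\end{proposition}

\begin{proof}
Fix a rectangle $\cS_1=\cS\cap\{|\Im z|<b_1\}$, and take $h=h_0$. Constants may depend on $b_1$. Let $\Re z>0$ and $0<\ve\ll\delta\ll1$, and let $V$ be a strict stable curve.

If $|V|\le2\delta$, put $\zeta_V=0$. Otherwise let $\zeta_V$ be a smooth cutoff that vanishes within $\delta/2$ of the ends of $V$ and equals $1$ beyond distance $\delta$. Define $G$ by \eqref{eq:G} with $\zeta=\zeta_Ve^{-za_V}$, whose $C^2$ norm is at most $C_\delta$. Let $\varrho_\ve$ be a smooth probability density on $[-\ve,\ve]$. Then
\[
F_z(V)=\int\varrho_\ve G\,dy-\int\varrho_\ve(y)\big(G(y)-G(0)\big)\,dy+\int_VF_z\,(1-\zeta_V)\,d\theta .
\]

The first term equals $\int F_z\Psi_{V,z}\,d\mu$. For fixed $\delta$ and $\ve$, the functions $\Psi_{V,z}$ are supported away from $\partial M$ and bounded in $C^2$. By \eqref{eq:charts} and the Arzel\`a--Ascoli theorem, this term defines a compact operator $\mathcal C(z)$ on $\fF$.

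In the second term, apply \eqref{eq:slide}, and then \eqref{eq:expand} on each arc $\gamma$. In the third term, apply \eqref{eq:expand} to the end arcs of $V$. The sum of these two terms becomes $(\mathcal R(z)F_z)(V)$ plus a source term, where $\mathcal R(z)$ is a linear operator on $\fF$. All the constructions are Borel in $V$ and analytic in $z\in\cS_1$. By Remark~\ref{rem:short} and the Cauchy--Schwarz inequality,
\[
\|\mathcal R(z)\|\le C\kappa(2\delta)+C_\delta\big(\ve+\kappa(C\sqrt\ve)\big).
\]
We define both operators to be zero on curves that are not strict. Choose $\delta$, and then $\ve$, so that $\|\cL_z\mathcal R(z)\|\le\frac14$ on $\cS_1$. Then choose $k$ so that $\|\cL_{z_0}\mathcal C(z_0)\cL_{z_0}^k\|\le\frac14$.

Recall that $\cL_z$ sees only strict curves. By \eqref{eq:main},
\[
\big(1-\cL_z\mathcal R(z)-\cL_z\mathcal C(z)\cL_z^k\big)F_z=\mathsf S(z)f,
\]
where $\mathsf S(z):\Lip\to\fF$ is analytic on $\cS_1$. The operator on the left is an analytic family of Fredholm operators, and it is invertible at $z_0$. By the analytic Fredholm theorem \cite[Theorem C.8]{DyZ}, its inverse is meromorphic on $\cS_1$, with singular coefficients of finite rank. This gives the continuation, since $b_1$ is arbitrary.

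By the identity theorem, the continuation stays in the closed subspace $\fB$ and satisfies \eqref{eq:main}. By Proposition~\ref{prop:short}, the right side of \eqref{eq:slide} then converges locally uniformly away from the poles. So \eqref{eq:slide} persists as well.
\end{proof}

\section{The cancellation estimate (Proposition~\ref{prop:cancel})}\label{sec:cancel}

In this section $z\in\cS$ is not a pole, $F=F_z$ with $|f|_{\Lip}\le1$, and
\[
b=\Im z,\qquad h=|b|^{-1/2}\le h_0 .
\]

\begin{proposition}\label{prop:cancel}
There is $b_0$ such that $\cE\lesssim h^2$ whenever $|b|\ge b_0$. In particular, $F_z$ has no poles with $|\Im z|>b_0$.
\end{proposition}

The second claim follows from the first. Indeed, $\|F_z\|\lesssim\jz h^{-1}\cE^{1/2}$ is then locally bounded.

Fix a smooth function $\zeta$, supported in $(-1,1)$, whose integer translates add up to $1$.

\begin{lemma}[Transverse square variation]\label{lem:var}
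Let $R_i$ be strips over intervals $[\theta_i-h,\theta_i+h]$, with widths $\ve_i\le7h$. Assume that no point lies in more than $K$ of them. Let $\Delta_i$ be the increment across $R_i$ of the function \eqref{eq:G} with base point $\theta_i$ and cutoff $\zeta((\theta-\theta_i)/h)$. Then
\[
\sum_i|\Delta_i|^2\lesssim K(\cE+h^2).
\]
\end{lemma}

\begin{proof}
We may discard the strips that miss $M$. Apply \eqref{eq:slide}.

The first term is $\lesssim(\ve_i/h)\max w(Q)$, where $Q$ ranges over the squares that meet $R_i$. Comparing areas, the strips that meet a given square satisfy $\sum\ve_i/h\lesssim K$. So the squares of these terms add up to $O(K\cE)$. The source terms are $O(\ve_ih)$, and their squares add up to $O(Kh^2)$.

Since $|z||I|\ve_i\lesssim1$, the square of the remaining term is
\[
\lesssim\sum_je^{-cj}\int\sum_{\gamma\in\mathcal A_j(\Gamma)}[F]_\gamma^2\;d\varpi(\Gamma).
\]
For fixed $j$ and $\Gamma$, the arcs that come from all the strips overlap at most $K$ times. So they split into $K$ families with disjoint interiors, and Proposition~\ref{prop:short} applies to each family.
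\end{proof}

\subsection{Orthogonality along thin tubes}

For a function $G$ on an interval, let $\|G\|_*^2$ be the sum of $\sup|G|^2$ and of the supremum of $\sum_i|G(y_{i+1})-G(y_i)|^2$ over increasing sequences $(y_i)$.

\begin{lemma}\label{lem:fourier}
Let $L\ge2$, and let $G_k$, $|k|\le2L$, be functions on an interval of length $2\pi$. With $\mathsf K$ ranging over intervals of integers,
\[
\int\max_{\mathsf K}\Big|\sum_{k\in\mathsf K}e^{\pm iky}G_k(y)\Big|^2dy\lesssim\log^4L\,\sum_k\|G_k\|_*^2 .
\]
\end{lemma}

\begin{proof}
Extend $G_k$ periodically. Then $\int|G_k(y+t)-G_k(y)|^2dy\lesssim t\|G_k\|_*^2$. Averaging over $0<t<1/N$ gives $\sum_{|j|\ge N}|\hat G_k(j)|^2\lesssim\|G_k\|_*^2/N$.

For fixed $\mathsf K$, separate the frequencies $|j|\le L$ from the rest and use orthogonality in $k$:
\[
\Big\|\sum_{k\in\mathsf K}e^{\pm iky}G_k\Big\|_{L^2}\lesssim\sum_{|j|\le L}\Big(\sum_{k\in\mathsf K}|\hat G_k(j)|^2\Big)^{1/2}+\sum_{k\in\mathsf K}\frac{\|G_k\|_*}{\sqrt L}
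\lesssim\log L\,\Big(\sum_{k\in\mathsf K}\|G_k\|_*^2\Big)^{1/2}.
\]
The last step applies the Cauchy--Schwarz inequality on dyadic blocks of $j$.

For the maximum we use the Rademacher--Menshov argument. Each $\mathsf K$ is a union of $O(\log L)$ dyadic intervals, and each $k$ lies in $O(\log L)$ of them. This costs a further factor $\log^2L$.
\end{proof}

Fix a large number $L$, and cover the cylinders by a grid of \emph{boxes} with side between $Lh/2$ and $Lh$. Take a box with centre $(\theta_0,p_0)$, a slope $s$, and an interval $\mathsf Y=[ih/L,(i+1)h/L]$, $i\in\mathbb Z$. Put $\ell(\theta)=p_0+s(\theta-\theta_0)$. The corresponding \emph{tube} $\ft$ is the set of strict stable curves $p=P(\theta)$ such that:
\begin{itemize}
\item the curve meets the box and has length at most $Lh$;
\item $|P'-s|\le L^{-2}$;
\item $P-\ell$ takes a value in $\mathsf Y$.
\end{itemize}
These curves lie in a parallelogram of length $O(Lh)$ and width $3h/L$. Let $w(\ft)=\sup_{V\in\ft}[F]_V$.

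\begin{lemma}[Tubes]\label{lem:tube}
Choose at most $K$ slopes for each box. If $L$ is large and $h$ is small enough in terms of $L$, then the tubes with these slopes satisfy
\[
\sum_\ft w(\ft)^2\lesssim K\,L\log^4L\;(\cE+h^2).
\]
\end{lemma}

The Cauchy--Schwarz inequality alone would give $L^2$ in place of $L\log^4L$.

\begin{proof}
Fix a box and a slope for which some tube is nonempty. Then the lines $\ell+y$, $|y|\lesssim Lh$, are admissible near the box. Put $\theta_k=\theta_0+kh$ and $\zeta_k=\zeta((\theta-\theta_k)/h)$ for $|k|\le2L$. Let $G_k$ be the function \eqref{eq:G} built from $\ell$, with base point $\theta_k$ and cutoff $\zeta_k$.

For each nonempty tube, choose a subarc $V$ of one of its curves with $w(\ft)\lesssim|\int_VFe^{za_V}d\theta|$. Write it as the graph of $P=\ell+Y$. Let $\mathsf K$ be the interval of those $k$ for which $P$ is defined on $[\theta_k-h,\theta_k+h]$. For $k\in\mathsf K$, let $G_k^V$ be the analogue of $G_k$ built from $P$.

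Let $w_k$ be the largest $w(Q)$ among the squares within $O(h)$ of the tube at $\theta=\theta_k$. For $k\in\mathsf K$, let $o_k$ be the oscillation of $G_k^V$ on $|y|\le h/L$, plus that of $G_k$ on the $3h/L$-neighbourhood of $\mathsf Y$. Each square is near $O(KL)$ tubes, and the strips that define the $o_k$ overlap $O(K)$ times. By Lemma~\ref{lem:var},
\begin{equation}\label{eq:errors}
\sum_\ft\sum_kw_k^2\lesssim KL\cE,\qquad\sum_\ft\sum_ko_k^2\lesssim K(\cE+h^2).
\end{equation}

We claim that
\begin{equation}\label{eq:straight}
G_k^V(0)=G_k(y')+O(o_k+w_k/L)\qquad\text{for all }y'\in\mathsf Y .
\end{equation}
Let $\varrho$ be a standard mollifier supported in $|y|\le h/L$. Then $G_k^V(0)=\int\varrho\,G_k^V\,dy+O(o_k)$. By Fubini's theorem, this integral is an integral over the lines $\ell+y$. On the line $\ell+y$ the integrand is that of $G_k(y)$ multiplied by
\[
\varrho\big(y-Y(\theta)\big)\exp\Big(-z\int_{\theta_k}^\theta\big(Y(\theta')-Y(\theta)\big)\,d\theta'\Big).
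\]
Since $|Y'|\le L^{-2}$ and $|z|h^2\lesssim1$, this factor differs from the constant $\varrho(y-Y(\theta_k))$ by $O(1/h)$ in $BV$ norm. Both vanish outside a $y$-interval of length $O(h/L)$. Hence
\[
\int\varrho\,G_k^V\,dy=\int\varrho(y-Y(\theta_k))\,G_k(y)\,dy+O(w_k/L),
\]
and \eqref{eq:straight} follows.

Now insert $1=\sum\zeta_k$ in the integral over $V$. The terms with $k\notin\mathsf K$ are confined to the ends of $V$ and contribute $O(\max_kw_k)$. For $k\in\mathsf K$, the $k$th term is $G_k^V(0)\exp(-z\int_{\theta_V}^{\theta_k}P)$, where $\theta_V$ is the left end of $V$. We have $|Y-y'|\lesssim h/L$ on an interval of length at most $Lh$. So the exponential equals
\[
e^{-ibhky'}\exp\Big(-ib\int_{\theta_0}^{\theta_k}\ell\Big)
\]
times a sequence in $k$ whose supremum and variation are $O(1)$. Let $\tilde G_k$ be $G_k$ multiplied by the second factor, a constant of modulus one. Since $bh=\pm1/h$, summation by parts gives
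\[
w(\ft)\lesssim\max_{\mathsf K'}\Big|\sum_{k\in\mathsf K'}e^{\mp iky'/h}\tilde G_k(y')\Big|+\sum_ko_k+\Big(\sum_kw_k^2\Big)^{1/2}\qquad(y'\in\mathsf Y).
\]

Square this, average over $y'\in\mathsf Y$, and sum over the tubes. By \eqref{eq:errors}, the last two terms contribute $O(KL(\cE+h^2))$. For each box and slope, the first term contributes
\[
\frac Lh\int_{|y|\lesssim Lh}\max_{\mathsf K'}\Big|\sum_{k\in\mathsf K'}e^{\mp iky/h}\tilde G_k(y)\Big|^2dy .
\]
Cut the range of $y$ into periods of length $2\pi h$, and apply Lemma~\ref{lem:fourier} on each. We obtain $L\log^4L$ times the sum of the $\|G_k\|_*^2$ over all $k$, periods, slopes and boxes. This sum is $O(K(\cE+h^2))$, by Lemma~\ref{lem:var} and the definition of $\cE$.
\end{proof}

\subsection{Nearly grazing collisions}

For each square $Q$ that meets $M$, fix a stable curve $V_Q$ meeting $Q$, with $|V_Q|\le h$ and $[F]_{V_Q}\ge w(Q)/2$. Let $N_\rho=\{\cos\vf\le\rho\}$.

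\begin{lemma}\label{lem:graze}
For every $\delta>0$ there is $\rho>0$ such that, for all small $h$,
\[
\sum_{Q\cap N_\rho\ne\emptyset}w(Q)^2\le\delta\,(\cE+h^2).
\]
\end{lemma}

\begin{proof}
Fix a large $L$, and let $\rho$ be a small multiple of $L^{-2}$. For small $h$, the relevant curves $V_Q$ lie in $N_{2\rho}$. Apply \eqref{eq:main} once. Cut the long components of $T^{-1}V_Q$ into pieces with length in $[Lh/2,Lh]$, and count the short components as pieces too.

The one-step factor $\lambda=m/(m+D)$ has supremum and variation $O(\rho)$. As in the proof of Proposition~\ref{prop:short}, $\sum_{V'}\|\lambda\|_{BV(V')}\lesssim L^{-1}+\rho\lesssim L^{-1}$. Therefore
\begin{equation}\label{eq:gr1}
w(Q)^2\lesssim h^6+L^{-1}\sum_{V'}\|\lambda\|_{BV(V')}[F]_{V'}^2 .
\end{equation}

Each piece $V'$ consists of lines that hit a lifted scatterer $B$ almost tangentially, on a given side. There are $O(1)$ choices of $B$ and of the side. Let $p=p_B(\theta)$ be the corresponding curve of tangent lines, and let $\mathsf d=|p-p_B(\theta)|$. Let $(r,\vf)$ denote the collision with $B$, and $\sigma^-$ its position on the line. The point of tangency has position $-p_B'$, so positive curvature gives
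\[
\mathsf d\asymp\cos^2\vf,\qquad|p_B'+\sigma^-|\lesssim\cos\vf .
\]
The slope of $V'$ is $-\sigma^--H(m,D)=p_B'+O(\rho)$. Hence $V'$ belongs to a tube of slope $p_B'(\theta_0)$, and $O(1)$ slopes per box suffice. We claim that the pieces assigned to a tube $\ft$, from all the $Q$, satisfy
\begin{equation}\label{eq:gr2}
\sum_{V'\in\ft}\|\lambda\|_{BV(V')}\lesssim L^{-1}.
\end{equation}

Fix $B$ and the side, and let $\mathsf m^2$ be the supremum of $\mathsf d$ on these pieces. Then $\mathsf m\lesssim\rho$, and $\|\lambda\|_{BV(V')}\lesssim\mathsf m$. Since $(Lh)^2\ll h/L$, the pieces lie in the region
\[
|\theta-\theta_0|\lesssim Lh,\qquad\max(0,\mathsf m^2-Ch/L)\le\mathsf d\le\mathsf m^2 .
\]
There, $\cos\vf\,|dr|=|dp+\sigma^-d\theta|$ and $d\vf=\cK\,dr-d\theta$. Thus $|dr|+|d\vf|\lesssim|d\theta|+|d\sqrt{\mathsf d}|$. So any two points of the region are joined inside it by a path whose $(r,\vf)$-length is $O(\Delta)$, where $\Delta=Lh+h/(L\mathsf m)$.

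Along this path the outgoing angle varies by $O(\Delta)$. The distance in $p$ from the outgoing line to $\partial M$ has differential $O(\mathsf m)(|dr|+|d\vf|)$, so it varies by $O(\mathsf m\Delta)=O(h)$. Hence the reflected region is within $O(h)$ of only $O(\Delta/h)$ squares. Each square contributes $O(1)$ pieces to $\ft$. The sum in \eqref{eq:gr2} is therefore $\lesssim\mathsf m\Delta/h\lesssim L\rho+L^{-1}$, as claimed.

By \eqref{eq:gr1}, \eqref{eq:gr2} and Lemma~\ref{lem:tube}, the sum in the statement is $\lesssim h^4+L^{-1}\log^4L\,(\cE+h^2)$. It remains to take $L$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cancel}}

We choose a large integer $n$, then thresholds $\rho_0,\dots,\rho_{n-1}$ in this order, and finally $h$ small. Apply \eqref{eq:main} $n$ times to each $V_Q$. At step $j<n$, stop the part of the current curves that lies in $N_{\rho_j}$, and pull back the rest. The squares of the source terms add up to $O_n(h^4)$, which is less than $h^2$ for small $h$.

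On the set where $\cos\vf_k>\rho_k$ for all $k<j$, the map $T^{-j}$ is given by one of finitely many compositions of reflections and translations of lines. We call these \emph{branches}. Each branch extends to a $C^1$ diffeomorphism on a neighbourhood of the closure of its domain.

\smallskip
\emph{Stopped parts.} There is $C_j$, depending only on $\rho_0,\dots,\rho_{j-1}$, with the following properties. Each $V_Q$ has at most $C_j$ parts stopped at step $j$. They have length at most $C_jh$, and their test functions have norm at most $C_j$. Each square meets such parts from at most $C_j$ squares $Q$. Hence the squares of their contributions add up to at most
\[
C_j'\sum_{Q'\cap N_{\rho_j}\ne\emptyset}w(Q')^2,
\]
with $C_j'$ independent of $\rho_j$. By Lemma~\ref{lem:graze}, we can choose the $\rho_j$ successively so that all stopped parts together contribute at most $\frac14(\cE+h^2)$ to $\cE$.

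\smallskip
\emph{Surviving parts.} The angles $\vf_k$ are monotone on each element of $\cG_n(V_Q)$, so the part of it that survives is connected. By (C1), $V_Q$ has $O(n)$ surviving pieces $V'$. For small $h$, $\lambda_n$ varies by less than a factor $2$ on each of them.

Let $L=L(V')$ be the power of $2$ with $L/2<\sup\lambda_n^{-1}\le L$. Then $|V'|\le Lh$. By Lemma~\ref{lem:dist}, the test function on $V'$ has norm $O(L^{\beta-1})$. We have $L\ge\lambda_*^{-n}$, and $L$ takes finitely many values once the thresholds are fixed.

Fix $L$ and a box. By (C2), $O(n)$ branches produce pieces that meet this box. Fix one of them. By \eqref{eq:H} and \eqref{eq:wronsk}, the images of all stable directions at a given point have slopes in an interval of length $O(L^{-2})$. This interval moves by $o(1)$ near the box as $h\to0$. So the pieces with $L(V')=L$ can be assigned to tubes using $K=O(n)$ slopes per box.

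By \eqref{eq:wronsk}, the derivative of the inverse branch has norm $O(L)$. It maps the direction of the tube to a vector of norm $O(L^{-1}+L\cdot L^{-2})=O(L^{-1})$. Up to $o(1)$, this derivative is constant near the box. So the parallelogram of the tube is mapped to a set of diameter $O(h)$, which is near only $O(1)$ squares $Q$. Taking all the branches into account, a tube receives $O(n^2)$ pieces.

By the Cauchy--Schwarz inequality and Lemma~\ref{lem:tube}, the contribution of the surviving parts to $\cE$ is
\[
\lesssim n\sum_LL^{2\beta-2}\,n^2\sum_\ft w(\ft)^2\lesssim n^4\sum_{L\ge\lambda_*^{-n}}L^{2\beta-1}\log^4L\;(\cE+h^2).
\]
The sum is over powers of $2$, and the implied constants do not depend on $n$ or on the thresholds. Since $\beta<\frac12$, we can choose $n$ at the outset so that this is at most $\frac14(\cE+h^2)$.

Altogether $\cE\le\frac12\cE+Ch^2$. As $\cE$ is finite, the proposition follows. \qed

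\section{Completing the proofs (resonance expansion and spectrum of $X$)}\label{sec:end}

\subsection{Proof of Theorem~\ref{main}}

Let $|f|_{\Lip},|g|_{\Lip}\le1$. Let $\mathsf C(t)$ be the part of $\int f\cdot g\circ\Phi_t\,d\nu$ that comes from trajectories with a collision in $[0,t]$. For $t>\tau_{\max}$ it is the whole correlation, and it is continuous in $t$. Decompose each trajectory at its last collision before time $t$. For $\Re z>0$, this gives
\[
\widehat{\mathsf C}(z):=\int_0^\infty e^{-zt}\mathsf C(t)\,dt=c_0\int_MF_z\,g_z\,d\mu,\qquad g_z(x)=\int_0^{\tau(x)}e^{-zs}g(\Phi_sx)\,ds,
\]
where $c_0$ is a normalising constant.

As in \eqref{eq:source}, $|g_z|\lesssim\jz^{-1}$ and $|dg_z|\lesssim|dr|+|d\vf|+|d(r\circ T)|$. The singularity curves of $T$ have focal distance at most $\tau_{\max}$. So they are transverse to the segments in \eqref{eq:charts}, and each segment crosses them $O(1)$ times. On a subarc $V$ of such a segment, we therefore have
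\begin{equation}\label{eq:gz}
\|g_z\pi_ie^{-za_V}\|_{BV}\lesssim\jz^{-1}+\int_V\omega\,d\theta,\qquad\omega=\frac1{\cos\vf}+\frac1{\cos\vf\circ T}.
\end{equation}
Note that $\omega\in L^q(\mu)$ for all $q<2$. Hence $F\mapsto\int Fg_z\,d\mu$ is an analytic family of bounded functionals on $\fB$. By Proposition~\ref{prop:mero}, $\widehat{\mathsf C}$ extends meromorphically to $\cS$. Its singular Laurent coefficients are bounded bilinear forms of finite rank in $(f,g)$. By Proposition~\ref{prop:cancel}, it has finitely many poles in $\Re z\ge-\upsilon'$ for each $\upsilon'<\upsilon$, and they lie in a set independent of $f$ and $g$.

Let $|b|>b_0$ and $h=|b|^{-1/2}$. Cut the segments in \eqref{eq:charts} into arcs of length at most $h$. Let $Q^*$ be the $Ch$-neighbourhood of $Q$. For $1<q<2$, H\"older's inequality and $\ell^q\subset\ell^2$ give
\[
\Big(\sum_Q\Big(\int_{Q^*}\omega\,d\mu\Big)^2\Big)^{1/2}\lesssim h^{2-2/q}\|\omega\|_{L^q}.
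\]
By \eqref{eq:gz} and Proposition~\ref{prop:cancel},
\[
|\widehat{\mathsf C}(z)|\lesssim\sum_Qw(Q)\Big(h^3+\int_{Q^*}\omega\,d\mu\Big)\lesssim h^{3-2/q}.
\]
Letting $q$ approach $2$, we get $|\widehat{\mathsf C}(z)|\le C_\eta|b|^{-1+\eta}$ on $\cS\cap\{|b|>b_0\}$ for every $\eta>0$. On $\Re z=1$, the bounds on $f_z$ and $g_z$ give $|\widehat{\mathsf C}(z)|\lesssim|b|^{-2}$.

Let $\upsilon'<\upsilon''<\upsilon$, and apply the two-constants theorem in the rectangle $[-\upsilon'',1]\times[b-1,b+1]$. Seen from $[-\upsilon',1]+ib$, the right side of the rectangle has harmonic measure bounded below, independently of $b$ and $\eta$. Taking $\eta$ small, we find $c'>0$ with
\[
|\widehat{\mathsf C}(z)|\le C_{\upsilon'}|b|^{-1-c'}\qquad\text{for }-\upsilon'\le\Re z\le1,\ \ |b|>b_0+1 .
\]

Choose $\upsilon'$ so that the line $\Re z=-\upsilon'$ contains no pole. For $t>\tau_{\max}$, write the Laplace inversion formula on $\Re z=1$, where it converges absolutely. Moving the contour to $\Re z=-\upsilon'$ gives
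\[
\int f\cdot g\circ\Phi_t\,d\nu=\sum_{\Re z>-\upsilon'}\sum_k\Pi_{z,k}(f,g)\,t^ke^{zt}+O(e^{-\upsilon't}).
\]
The sum is finite, and the forms $\Pi_{z,k}$ are multiples of the singular Laurent coefficients. The same bound is trivial for $t\le\tau_{\max}$.

There are no poles with $\Re z>0$. The flow is mixing \cite{Si}, \cite[Chapter 6]{CM}, so the terms with $\Re z=0$ converge to $\int f\,d\nu\int g\,d\nu$. An exponential polynomial with imaginary exponents that converges is constant, so these terms equal that product.

Let $\Res$ be the set of remaining poles, for all $f,g$ and all $\upsilon<\chi/2$. The poles and the forms do not depend on $\upsilon$, by uniqueness of meromorphic continuation. Since $\upsilon'$ can be taken arbitrarily close to $\chi/2$, the theorem follows. \qed

\subsection{Proof of Corollary~\ref{cor:finite}}

We use two properties of $\mathcal B$ from \cite[\S2.3 and Lemma 3.9]{BDL}. First, it is generated by the functions $f\circ\Phi_{-t}$, $t\ge0$, where $f$ is $C^2$ and continuous across collisions. Second, it embeds injectively in the dual of $C^1(\Omega_0)$.

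Let $z_1\in\Sigma$, with spectral projector $\Pi\ne0$. Since $\Pi$ commutes with the semigroup, $\Pi f\ne0$ for some such $f$. So $\langle\Pi f,g\rangle\ne0$ for some $g\in C^1(\Omega_0)$, and $\langle(z-X)^{-1}f,g\rangle$ has a pole at $z_1$.

For $\Re z>0$, this function is the Laplace transform of the correlation of $f$ and $g$. By Theorem~\ref{main}, its poles in $\Re z>-\chi/2$ lie in $\Res\cup\{0\}$. By \eqref{eq:chi}, $\upsilon_{ess}<\chi/2$. Hence $\Sigma\subset\Res_{\upsilon_{ess}}\cup\{0\}$, which is a finite set. \qed

\end{document}
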